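# A Polynomial Automorphism of ℂ⁴ with No Attractor at Infinity

Claude

*Autonomous unpublished manuscript*

## I. Introduction

Let $H(x,y)=(p(x)-ay,\,x)$ be a Hénon mapping of $\mathbb C^2$. Following [HO], Hubbard, Papadopol and Veselov [HPV] extended $H$ to a closed 4-ball by blowing up its points of indeterminacy infinitely often. The boundary sphere contains an attracting solenoid and a repelling one. They expected their method to help in understanding rational maps quite generally.

An attractor at infinity splits the dynamics into a recurrent part and a wandering open set of escaping orbits. The theories of regular and weakly regular automorphisms of $\mathbb C^k$ start from such a splitting ([Si], [GS]). We show that in general there is none, whatever compactification is used. The points of indeterminacy can send orbits back from infinity, to almost anywhere.

**Theorem I.1.** *There is a volume-preserving polynomial automorphism $f$ of $\mathbb C^4$ with the following properties. Let $\Omega$ be the interior of the set of points with bounded forward orbit.*

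a) *Outside a set of finite volume, every orbit tends to infinity in both directions of time. In particular $\Omega$ has finite volume.*

b) *Some forward orbit has a closure $X$ of density one. More precisely, while the ball $\{|p|\le r\}$ has volume of order $r^8$,*
$$\operatorname{vol}\bigl(\{|p|\le r\}\setminus X\bigr)=O(r^6).$$

c) *If $U$ and $V$ are open sets, neither contained in $\Omega$, then $f^n(U)\cap V\ne\emptyset$ for arbitrarily large $n$.*

d) *No point of $\mathbb C^4$ is wandering.*

**Corollary I.2.** *Let $M$ be a compact Hausdorff space containing $\mathbb C^4$ as a dense subset, to which $f$ extends continuously. If $T\subset M$ is open and $f(\overline T)\subset T$, then $T=\emptyset$ or $T=M$.*

In $\mathbb C^2$, the classification of [FM] shows that every orbit closure of a polynomial automorphism has finite volume. Widespread recurrence and dense stable manifolds are known for generic *transcendental* conservative automorphisms ([FS], [PVW]). Those proofs use approximation in an infinite-dimensional group and do not apply in bounded degree.

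For algebraic maps, the closest earlier work we know concerns the effect of indeterminacy on escape rates. See [CF] and [GS] for automorphisms, [DDS] for non-invertible maps of $\mathbb C^2$, and [DG, §6.1] for a rational map with dense indeterminacy orbits.

The theorem stops short of an orbit dense in all of $\mathbb C^4$. By (c), there is one if $\Omega=\emptyset$. We have not been able to prove that $\Omega$ is empty, nor that $X$ has interior points. We also leave dimension 3 open.

The mapping is a Hénon mapping in vector variables $v,w\in\mathbb C^2$:
$$f(v,w)=\bigl(h(v)G(v)+Rw,\ v\bigr).$$
Here $R$ is a reflection, $G$ is the homogeneous lift of a Lattès map, and $h$ is a polynomial, odd under $R$. The proof has three steps.

**Volume.** An orbit far out which has started to grow can stop only in a set of finite volume. This gives (a).

**Spreading.** Along a growing orbit, the direction of $v$ moves essentially by the Lattès map. Passing near a zero of $h$ slows the growth by an adjustable amount. So the images of a small 2-dimensional disc reach prescribed directions at *all* large radii.

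**Reflection.** An orbit which hits the mirror of $R$ retraces its own past, reflected; this is the usual mechanism of reversible systems [De]. We show that an orbit which narrowly misses the mirror can be made to retrace the past of a *different* orbit.

### Outline of the paper

- Section II: The mapping.
- Section III: Almost every orbit far out escapes.
- Section IV: Plaques spread out.
- Section V: Coming back from infinity.
- Section VI: Proof of the main theorem.

## II. The mapping

We use maximum norms. For $v=(x,y)\ne0$, the *direction* of $v$ is $[v]=x/y\in\mathbb P^1$. Set $R(x,y)=(-x,y)$.

### The dynamics of directions

Let $G$ be the third iterate of $(x,y)\mapsto(x^2-2y^2,x^2)$. It is homogeneous of degree 8, vanishes only at $0$, and satisfies $G\circ R=G$. It induces on directions the third iterate $L$ of $z\mapsto1-2/z^2$. This quadratic map has critical orbit $0\mapsto\infty\mapsto1\mapsto-1\mapsto-1$.

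Thus $L$ is a Lattès map of type $(2,4,4)$ with postcritical set $\{\infty,1,-1\}$. We use two standard facts [Mi].

- Every backward orbit of $L$ is dense.
- There are a flat torus, an affine self-map $\alpha$ of it expanding by $\sqrt8$, and a holomorphic map $\Theta$ from the torus onto $\mathbb P^1$, with local degrees at most 4, such that $L\circ\Theta=\Theta\circ\alpha$.

The point $z_*=1+i$ is a repelling fixed point of $L$ and is not postcritical. So it has eight distinct preimages, none equal to $0$ or $\infty$. Choose two of them, $\beta_1$ and $\beta_2$, such that $\pm z_*,\pm\beta_1,\pm\beta_2$ are distinct. For $z$ near $z_*$, choose holomorphic vectors $b_i(z)$ with
$$G(b_i(z))=(z,1),\qquad [b_i(z_*)]=\beta_i,$$
and write $b_i=b_i(z_*)$.

### The scalar factor

Fix $K=120$ and an odd integer $d\ge100K$. We make no attempt to keep these small. Set $m=d-8$ and $Q(s)=s^d+s^{d-1}$.

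Given $\lambda\ne0$, call a direction $E=[e]$ *good* if the system
$$Q(s)=Q(\lambda s'),\qquad \det(s'b_2-sb_1,\,e)=0\tag{2.1}$$
has a solution $(s,s')$ with invertible Jacobian at which $Q(s)Q'(s)Q'(\lambda s')\neq0$.

**Lemma II.1.** *If $|\lambda|$ is large, then for every $E\in\mathbb P^1$ at least one of $E$ and $-E$ is good.*

*Proof.* Write $E\ne\beta_2$ as $[\lambda^{-1}\mu b_2-b_1]$ with $\mu\in\mathbb C$. The second equation says $\lambda s'=\mu s$. The first becomes
$$s^{d-1}\bigl((1-\mu^d)s+1-\mu^{d-1}\bigr)=0,$$
which has the root $s(\mu)=-(1-\mu^{d-1})/(1-\mu^d)$.

Both $s(\mu)$ and $\mu s(\mu)$ are non-constant rational functions. Hence $E$ is good unless $\mu$ lies in a finite set depending only on $d$. For $|\lambda|$ large, a direction which is not good is therefore $\beta_2$ or close to $\beta_1$. This set of directions is disjoint from its negative. ∎

**Lemma II.2.** *There are a number $\lambda$ as in Lemma II.1 and homogeneous polynomials $h_m,h_{m-1}$ of degrees $m,m-1$, both odd in $x$, such that:*

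a) *The zeros of $h_m$ in $\mathbb P^1$ are simple. Those lying in the grand orbits of $0$ and $z_*$ under $L$ are exactly $0,\pm\beta_1,\pm\beta_2$.*

b) *With $\lambda_1=1$ and $\lambda_2=\lambda$,*
$$h_m(b_i(z))=\lambda_i^d(z-z_*)+O\bigl((z-z_*)^2\bigr),\qquad h_{m-1}(b_i)=\lambda_i^{d-1}.$$

*Proof.* Take
$$h_m=Cx(x^2-\beta_1^2y^2)(x^2-\beta_2^2y^2)\prod_{j=1}^{(m-5)/2}(x^2-\gamma_j^2y^2),$$
with the $\pm\gamma_j$ distinct and outside the two countable grand orbits. The derivatives $a_i$ of $h_m(b_i(z))$ at $z_*$ are non-zero. Taking $\gamma_1$ near $\beta_1$ makes $|a_2/a_1|$ as large as we like. Choose $C$ so that $a_1=1$, and let $\lambda^d=a_2$.

Finally, take $h_{m-1}=xy^{m-4}(c_1x^2+c_2y^2)$ and solve for $c_1,c_2$. This is possible since $\beta_1^2\ne\beta_2^2$. ∎

Now define
$$h=h_m+h_{m-1},\qquad F=hG,\qquad f(v,w)=(F(v)+Rw,\ v).$$
The map $f$ is a polynomial automorphism with Jacobian $-1$. Its orbits are the sequences $(v_n,v_{n-1})$ with
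$$v_{n+1}=F(v_n)+Rv_{n-1}.\tag{2.2}$$
Since $F\circ R=-F$, the involution $\sigma(v,w)=(Rw,Rv)$ satisfies $\sigma f\sigma=f^{-1}$.

Note that $[F(v)]=L[v]$ whenever $h(v)\neq0$. Euler's identity gives
$$\det DF=\tfrac18\,h\,h^*\det DG,\qquad h^*=d\,h_m+(d-1)h_{m-1}.\tag{2.3}$$

Let $Z\subset\mathbb P^1$ be the finite set of zeros of $h_m\det DG$. The point $0$ and the critical points of $L$ are mapped by $L$ into $\{\infty,1,-1\}$, and $\pm\beta_i$ are mapped to $z_*$. So Lemma II.2(a) shows:

**(2.4)** *The set $Z$ contains neither $z_*$ nor $-z_*$. It also contains no preimage of $-z_*$, $\pm\beta_i$ or $0$ under any $L^n$, $n\ge1$.*

From now on, constants may depend on $F$. The notation $A\asymp B$ means that $A/B$ lies between two positive constants.

## III. Almost every orbit far out escapes

Fix $r_0$ large enough for the estimates below. Call $v\in\mathbb C^2$ *regular* if
$$|v|>r_0,\qquad |h(v)|>|v|^{m-K},\qquad|\det DF(v)|>|v|^{2d-2-K}.$$
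This condition is open and invariant under $R$.

**Lemma III.1.** a) *If $|v|>r_0$ and $\operatorname{dist}([v],Z)\ge|v|^{-1/2}$, then $v$ is regular.*

b) *The irregular points with $r\le|v|\le2r$ have volume $O(r^{-10})$.*

*Proof.* Work where $v=y(z,1)$ with $|z|\le1$; the other chart is similar. For fixed $y$, the polynomials $h/y^m$ and $h^*/y^m$ in $z$ are $O(1/|y|)$-perturbations of fixed polynomials with simple zeros. The form $\det DG$ has degree 14.

Under the hypothesis of (a), $|h|$ and $|h^*|$ are therefore at least $c|v|^{m-1/2}$, and $|\det DG|\ge c|v|^7$. Now apply (2.3).

For (b), equation (2.3) shows that a large irregular point satisfies one of
$$|h|\le|v|^{m-7},\qquad|h^*|\le|v|^{m-7},\qquad|\det DG|\le|v|^{14-98}.$$
For fixed $y$, each of these confines $z$ to boundedly many discs of radius $O(r^{-7})$. The volume is thus $O(r^4\cdot r^{-14})$. ∎

Call $p=(v,w)$ *ascending* if $v$ is regular and $|w|\le|v|^2$. Call it *descending* if $\sigma p$ is ascending, and *escaping* if $f^n(p)$ is ascending for all $n\ge0$. Set
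$$W_0=\{(v,w): v\text{ irregular},\ |w|\le|v|^2\},\qquad W=W_0\cup\sigma W_0\cup\{|p|\le1\}.$$
Every point outside $W$ is ascending or descending. With $\psi(p)=1+\log^+|p|$, Lemma III.1(b) gives $\int_W\psi<\infty$.

If $p=(v,w)$ is ascending, then $|F(v)+Rw|\ge|v|^{d-K-1}$. It follows that:

**(3.1)** *If $p$ is ascending, then $|f(p)|\ge|p|^2$. The point $f(p)$ is not descending, and it is either ascending or in $W$.*

The symmetric statement holds for descending points and $f^{-1}$.

**Proposition III.2.** *Let $\mathcal N$ be the set of points whose forward orbit visits $W$ infinitely often.*

a) *Every point outside $\mathcal N$ has an escaping forward iterate.*

b) *The set $\mathcal N$ has finite volume.*

c) *The interior of $\mathcal N$ is $\Omega$, and $\sigma\Omega=\Omega$.*

*Proof.* (a) A forward orbit avoiding $W$ cannot descend forever. Indeed its norms would satisfy $r_0<|p_{n+1}|\le|p_n|^{1/2}$ for all $n$. So one of its points is ascending, and by (3.1) that point is escaping.

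(b) The first return map $T$ of $W'=W\cap\mathcal N$ is injective and preserves volume. Since $W'$ has finite volume, $T$ is onto up to a null set. The union of the orbit segments from $p$ to $Tp$, for $p\in W'$, is therefore invariant under $f^{-1}$ up to a null set. Hence it is almost all of $\mathcal N$.

Let $p_0,\dots,p_\tau=Tp_0$ be such a segment, and let $0<k<\tau$. By (3.1), $\log|p_k|\le2^{k-\tau}\log|p_\tau|$ if $p_k$ is ascending, and $\log|p_k|\le2^{-k}\log|p_0|$ if it is descending. Also $\log|p_k|\ge1$. So
$$\sum_{k<\tau}\psi(p_k)\le C\bigl(\psi(p_0)+\psi(Tp_0)\bigr),$$
and $\int_{\mathcal N}\psi\le2C\int_W\psi<\infty$.

(c) By (a), $\Omega\subset\mathcal N$. Conversely, let $U\subset\mathcal N$ be open. For every $n\in\mathbb Z$,
$$\int_U\log^+|f^n|\le\int_{\mathcal N}\psi .$$
These functions are non-negative and plurisubharmonic, so they are locally uniformly bounded on $U$. Thus points of $U$ have bounded orbits in both directions, which proves both assertions. ∎

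## IV. Plaques spread out

A *plaque* of radius $\varepsilon$ centered at $(u,w)$, where $|w|\le|u|^2$, is a graph
$$\{(v,\varphi(v)):v\in B(u,\varepsilon)\},$$
with $\varphi$ holomorphic, $\varphi(u)=w$ and $\|D\varphi\|\le1$. If $\varepsilon=|u|^{-K}$, we call it a *full plaque over $u$*.

The image of a plaque under $f$ is the graph of the inverse of $F+R\varphi$.

**Lemma IV.1.** *Let $u$ be regular, $r=|u|$ and $\varepsilon\le r^{-K}$. Let $\varphi$ be holomorphic on $B(u,\varepsilon)$ with $\|D\varphi\|\le1$. Then $\Phi=F+R\varphi$ is injective, and its image contains $B(\Phi(u),\varepsilon r^{d-K-2})$. Moreover $\|D\Phi^{-1}\|\le r^{K+2-d}$.*

*Proof.* Regularity gives $\|DF(u)^{-1}\|\le Cr^{K+1-d}$. On the ball, $\|D\Phi-DF(u)\|\le Cr^{d-2-K}$. So the derivative of $DF(u)^{-1}\Phi$ is within $C/r$ of the identity. The inverse function theorem gives the result. ∎

Taking $\varphi=0$, we obtain an inverse branch $g_u$ of $F$. It is defined on $B(F(u),r^{d-2K-2})$ and sends $F(u)$ to $u$.

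**Proposition IV.2.** *Let $\Pi$ be a plaque centered at an escaping point. Let $\mathcal A$ be the set of $u$ such that some $f^n(\Pi)$, $n\ge0$, contains a full plaque over $u$. Then $\mathcal A$ contains every sufficiently large $u$ whose direction is sufficiently near $\{\pm\beta_1,\pm\beta_2\}$.*

We first need a fact about $L$. Its proof is a simple case of Schmidt's game [Sc].

**Lemma IV.3.** *There is $c>0$ such that every disc of small radius $\eta$ in $\mathbb P^1$ contains a point whose orbit lands on $z_*$ and stays at distance at least $c\eta^4$ from $Z$.*

*Proof.* Let $\tilde Z=\Theta^{-1}(Z)$ have $q$ points. Given $nq$ points of the plane, any disc of radius $\rho$ contains a disc of radius $\rho/M$ at distance at least $\rho/M$ from all of them, with $M=O(\sqrt{nq})$. Fix $n$ with $8^{n/2}\ge2M$. Then fix $\rho_0$ so that discs of radius $2\cdot8^{n/2}\rho_0$ embed in the torus.

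Let $D$ be a disc of radius $\rho\le\rho_0$ in the torus. At most $nq$ points of the doubled disc reach $\tilde Z$ at times $0,\dots,n-1$. So $D$ has a subdisc whose images at these times stay $\rho/M$ away from $\tilde Z$, and whose $n$-th image has radius at least $2\rho$.

Start with a disc of radius $\asymp\eta$ projecting into the given one, and repeat until the radius exceeds $\rho_0$. The last disc meets a fixed finite $\rho_0$-dense set lying over the backward orbit of $-z_*$. By (2.4), the orbits of this finite set stay a definite distance from $\tilde Z$.

We get an orbit which stays $c\eta$ away from $\tilde Z$. Since $\Theta$ has local degrees at most 4, its projection is as required. ∎

*Proof of Proposition IV.2.* By Lemma IV.1, the image of a full plaque over a regular point $u$ contains a full plaque over $F(u)$. Since $F$ is open at regular points, we have:

**(4.1)** *If $u\in\mathcal A$ is regular, then $F(u)\in\mathcal A$. The same holds for $\operatorname{int}\mathcal A$.*

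So we may work with the simpler map $F$.

**Step 1: reaching the direction $z_*$.** Let $(v_n,v_{n-1})$ be the orbit of the center of $\Pi$. By Lemma IV.1, $f^n(\Pi)$ contains a plaque centered there, whose radius is bounded below independently of $n$. For large $n$ it therefore contains a full plaque.

Apply the lemma once more, and note that $(2K+2)/d<1/40$. This gives
$$B(v_n,r^{39/40})\subset\mathcal A,\qquad r=|v_n|,$$
for all large $n$.

Now use Lemma IV.3 with $\eta\asymp r^{-1/40}$. This ball contains a point whose direction lands on $z_*$ while staying $cr^{-1/10}$ away from $Z$. Its $F$-orbit is regular by Lemma III.1(a). Thus $\operatorname{int}\mathcal A$ contains arbitrarily large points of direction $z_*$.

**Step 2: covering annuli.** Choose a small disc $\Delta$ about $z_*$ with $\overline\Delta\cap Z=\emptyset$, which the inverse branch $\ell$ of $L$ fixing $z_*$ contracts into itself. In the coordinates $v=y(z,1)$, with $z\in\Delta$, the map $F$ is
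$$(y,z)\mapsto\bigl(y^d(H_0(z)+H_1(z)/y),\ L(z)\bigr),$$
where $H_0$ is bounded away from zero.

Let $y_n(y,z)$ be the first coordinate of $F^n(y,\ell^nz)$. For $|y|$ large,
$$d^{-n}\log y_n=\log y+\sum_{k<n}d^{-k-1}\log\Bigl(H_0(\ell^{n-k}z)+\frac{H_1(\ell^{n-k}z)}{y^{(k)}}\Bigr),$$
where $y^{(k)}$ is the first coordinate of the $k$-th point of this orbit. As $n\to\infty$, this converges to a non-constant holomorphic function $b(y)=\log y+O(1)$, independent of $z$. The convergence is uniform in $z\in\Delta$ and locally uniform in $y$.

Let $\Gamma$ be the set of $\gamma>0$ lying in an open interval $I$ such that
$$\{y(z,1): z\in\Delta,\ \log|y|\in d^nI\}\subset\mathcal A\quad\text{for all large }n.$$
Clearly $d\Gamma=\Gamma$.

Suppose $y_0(z_*,1)\in\operatorname{int}\mathcal A$ is large. By Rouché's theorem, for large $n$ the function $d^{-n}\log y_n(\cdot,z)$ maps a small neighborhood of $y_0$ over a fixed disc about $b(y_0)$. With (4.1), this shows
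$$\operatorname{Re}b(y_0)\in\Gamma.\tag{4.2}$$
In particular $\Gamma\ne\emptyset$.

Each of the points $\pm\beta_i$ has an iterated preimage in $\Delta$. By (2.4), the orbit of this preimage avoids $Z$ until it reaches $\pm\beta_i$, say after $k$ steps. On each nearby line, $F^k$ is a polynomial of degree $d^k$, with bounded coefficients and leading coefficient bounded away from zero.

Hence there is an open neighborhood $Y$ of $\{\pm\beta_1,\pm\beta_2\}$ with the following property. Every $\gamma\in\Gamma$ lies in an open interval $I'$ such that
$$\{u:[u]\in Y,\ \log|u|\in d^nI'\}\subset\mathcal A\quad\text{for all large }n.\tag{4.3}$$

**Step 3: slowing down.** Let $\gamma\in\Gamma$ and $0<\theta<1/3$. We claim that $(1-\theta/d)\gamma\in\Gamma$.

Fix an iterated preimage $z^\dagger\in\Delta$ of $-z_*$. The points $\ell^j(z^\dagger)$ tend geometrically to $z_*$. So for large $n$ there are $j$ and $\zeta$ with
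$$L(\zeta)=\ell^j(z^\dagger),\qquad|\zeta-\beta_1|\asymp\exp(-\theta\gamma d^n).$$
Let $u$ move on a real ray of direction $\zeta$, with $\log|u|=\gamma'd^n$ and $\gamma'$ in a fixed small interval about $\gamma$. Then $u$ is regular, and $u\in\operatorname{int}\mathcal A$ by (4.3). Also $|h(u)|\asymp|\zeta-\beta_1||u|^m$, so
$$\log|F(u)|=d^{n+1}(\gamma'-\theta\gamma/d)+O(1).$$

The following directions stay in a fixed compact set disjoint from $Z$, and reach $z_*$. At each of these steps $\log|F(v)|=d\log|v|+O(1)$. By (4.2) and $d\Gamma=\Gamma$, the set $\Gamma$ contains a number
$$\gamma'-\theta\gamma/d+O(d^{-n})$$
depending continuously on $\gamma'$. For large $n$, the intermediate value theorem proves the claim.

The claim and $d\Gamma=\Gamma$ give $\Gamma=(0,\infty)$. Covering $[1,d]$ by finitely many of the intervals $I'$ in (4.3) finishes the proof. ∎

## V. Coming back from infinity

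**Theorem V.1.** *Let $\Pi$ and $\Pi'$ be plaques centered at escaping points. Then $f^n(\Pi)\cap\sigma\Pi'\ne\emptyset$ for arbitrarily large $n$.*

*Proof.* We will construct two solutions $(v_n)$ and $(v'_n)$ of (2.2). The initial points $(v_0,v_{-1})$ and $(v_0',v_{-1}')$ will lie in forward images of $\Pi$ and $\Pi'$ respectively. For some arbitrarily large $N$, they will satisfy
$$v'_N=Rv_N,\qquad v'_{N-1}-v_{N-1}=RF(v_N).\tag{5.1}$$
These equations say that $(v_{N+1},v_N)=\sigma(v'_N,v'_{N-1})$. Since $\sigma f\sigma=f^{-1}$, the theorem will follow.

The two solutions will be far apart at time $0$ and very close from time $1$ on. Condition (5.1), carried backwards, prescribes the direction of $v_0'-v_0$. We have no control over this direction, and Lemma II.1 is designed to realize any direction at all.

### A path to the mirror

Choose $z^0\in\Delta$ and $k\ge1$ with $L^k(z^0)=0$. For large $j$, set
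$$z_1=\ell^j(z^0),\qquad z_n=L^{n-1}(z_1),\qquad N=j+k+1,$$
$$\varepsilon=z_1-z_*,\qquad t=1/|\varepsilon|.$$
Then $z_N=0$, and $t\to\infty$ with $j$. By (2.4), $z_1,\dots,z_{N-1}$ lie in a fixed compact set disjoint from $Z$. All constants below are independent of $j$.

Let $F_d=h_mG$ be the leading part of $F$. For $z\notin Z$, let $A(z)$ be the projective transformation induced by $R\,DF_d(v)$, where $[v]=z$. Set
$$E_j=A(z_1)\cdots A(z_{N-1})\,[RG(0,1)].$$
Passing to a subsequence, write $E_j=[e_j]$ with unit vectors $e_j\to e$.

We may assume that $[e]$ is good. Otherwise $[Re]$ is good, and we replace both $b_i(z)$ by $Rb_i(z)$ below. This only changes the sign of both functions $Q_i$ in (5.2). Let $(s_*,s'_*)$ be a solution of (2.1) as in the definition of a good direction.

### Two orbits of $F$ which merge

By Lemma II.2(b),
$$F\bigl(s\,b_i(z_1)/\varepsilon\bigr)=\varepsilon^{1-d}Q_i(s,\varepsilon)\,(z_1,1),\qquad Q_i(s,0)=Q(\lambda_is),\tag{5.2}$$
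with $Q_i$ holomorphic near $\varepsilon=0$. Since $Q'(\lambda s'_*)\ne0$, the equation $Q_1(s,\varepsilon)=Q_2(s',\varepsilon)$ defines $s'$ near $s'_*$ as a holomorphic function of $s$, on a fixed small disc about $s_*$. Set
$$u_0=s\,b_1(z_1)/\varepsilon,\qquad u_0'=s'\,b_2(z_1)/\varepsilon,\qquad u_n=F^n(u_0)=F^n(u_0')\quad(n\ge1).$$
Then
$$|u_0|\asymp|u_0'|\asymp t,\qquad|u_1|\asymp t^{d-1},\qquad|u_{n+1}|\asymp|u_n|^d\quad(1\le n<N).$$
The points $u_1,\dots,u_{N-1}$ are regular, and $u_N$ lies on the mirror $x=0$.

The points $u_0$ and $u_0'$ are regular too. Indeed, at $u=\tau b_i(z_1)$ with $\tau=s/\varepsilon$, we have
$$\tau^8h(u)=\varepsilon^{1-d}Q_i,\qquad\tau^8h^*(u)=\varepsilon^{1-d}s\,\partial_sQ_i .$$
So $|h|\asymp|h^*|\asymp t^{m-1}$ at both points, while $|\det DG|\asymp t^{14}$.

The functions
$$\chi_j(s)=\varepsilon\det(u_0'-u_0,\,e_j)$$
converge uniformly to a function with a simple zero at $s_*$. So $\chi_j$ has a zero $s_j\to s_*$, and a uniformly Lipschitz inverse branch taking $0$ to $s_j$, defined on a fixed disc about $0$.

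By Proposition IV.2, forward images of $\Pi$ and $\Pi'$ contain full plaques over $u_0(s_j)$ and $u_0'(s_j)$ respectively. Let these be the graphs of $\varphi$ and $\varphi'$. From now on, the parameters $(s,\xi)$ range over the bidisc
$$\mathcal D=\{|s-s_j|\le t^{-K-2},\ |\xi|\le1\}.$$
On $\mathcal D$, the points $u_0$ and $u_0'$ move by $O(t^{-K-1})$. They therefore stay well inside the domains of $\varphi$ and $\varphi'$.

### Two orbits of $f$

Set $v_N=u_N+(\xi,0)$ and $v_{-1}=\varphi(v_0)$, and consider the system
$$v_n=g_{u_n}(v_{n+1}-Rv_{n-1}),\qquad0\le n<N,$$
on the set of sequences satisfying
$$|v_n-u_n|\le|u_n|^{K+5-d},\qquad0\le n<N.\tag{5.3}$$
The argument of $g_{u_n}$ is within $|u_n|^3$ of $u_{n+1}$. So by Lemma IV.1, the right side preserves (5.3) and is a contraction for the supremum norm. Its fixed point solves (2.2) and depends continuously on $(s,\xi)$.

Construct $(v_n')$ in the same way from $u_0'$ and $\varphi'$, with $v_N'=u_N-(\xi,0)$. The first equation of (5.1) then holds.

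### The matching equation

The differences $\delta_n=v_n'-v_n$ satisfy
$$\delta_{n+1}=M_n\delta_n+R\delta_{n-1},\qquad1\le n<N,\tag{5.4}$$
where
$$M_n=\int_0^1DF(v_n+\tau\delta_n)\,d\tau=DF_d(u_n)+O(|u_n|^{d-2}).$$
Both singular values of $DF_d(u_n)$ are $\asymp|u_n|^{d-1}$.

Write $h=x\tilde h$. Let $(\eta_n)$ be the solution of the linear recursion (5.4) with
$$\eta_N=(-2,0),\qquad\eta_{N-1}=\tilde h(v_N)\,RG(v_N).$$
Then $\delta_N=\xi\eta_N$, and the second equation of (5.1) reads $\delta_{N-1}=\xi\eta_{N-1}$.

It is enough to arrange
$$\delta_0=\xi\eta_0.\tag{5.5}$$
Indeed, $\delta-\xi\eta$ then solves (5.4) and vanishes at $0$ and $N$. Since $\|M_n^{-1}\|<1/2$, looking at its largest term shows that it vanishes identically.

We now estimate $\eta_0$. The zero of $h_m$ at the direction $0$ is simple, so $|\eta_{N-1}|\asymp|u_N|^{d-1}$. Also $[\eta_{N-1}]$ is within $C/|u_N|$ of $[RG(0,1)]$. Downward induction gives $|\eta_{n-1}|\ge|\eta_n|$ and
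$$\eta_{n-1}=-R\,DF_d(u_n)\eta_n+O\bigl(|u_n|^{d-2}|\eta_n|\bigr).$$
So $[\eta_{n-1}]$ is within $C/|u_n|$ of $A(z_n)[\eta_n]$. The maps $A(z_n)$ are uniformly Lipschitz on $\mathbb P^1$, and $|u_n|$ grows doubly exponentially. Hence
$$\operatorname{dist}([\eta_0],E_j)\le\sum_{n=1}^N\frac{C^n}{|u_n|}=O(t^{1-d}),\qquad|\eta_0|\ge|u_1|.$$

Choose a linear form $\pi$ of norm one with $\pi(e_j)=1$. Equation (5.5) is equivalent to the pair of equations
$$\xi=\frac{\pi(\delta_0)}{\pi(\eta_0)},\qquad\varepsilon\det\Bigl(\delta_0,\frac{\eta_0}{\pi(\eta_0)}\Bigr)=0.$$
The right side of the first is $O(t^{2-d})$. By (5.3) and the estimate on $[\eta_0]$, the second has the form
$$\chi_j(s)=\kappa(s,\xi),$$
where $\kappa$ is continuous and $O(t^{K+4-d})$.

For large $j$, the continuous map
$$(s,\xi)\mapsto\bigl(\chi_j^{-1}(\kappa(s,\xi)),\ \pi(\delta_0)/\pi(\eta_0)\bigr)$$
therefore sends $\mathcal D$ into itself. By Brouwer's theorem it has a fixed point, which solves (5.5). ∎

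## VI. Proof of the main theorem

*Proof of Theorem I.1(a), (c) and (d).* By Proposition III.2 and (3.1), part (a) holds with exceptional set $\mathcal N\cup\sigma\mathcal N$.

For (c), Proposition III.2 shows that neither $U$ nor $\sigma V$ is contained in $\mathcal N$. So some forward images $f^a(U)$ and $f^{a'}(\sigma V)$ contain escaping points. Being open, they contain small plaques $\Pi$ and $\Pi'$ centered at these points; take $\varphi$ constant. Since $\sigma\Pi'\subset f^{-a'}(V)$, Theorem V.1 gives (c).

For (d), let $U$ be open and non-empty. If $U\not\subset\Omega$, apply (c) with $V=U$. If $U\subset\Omega$, apply Poincaré recurrence to the invariant set $\Omega$, which has finite volume. ∎

### The large orbit

To visit infinitely many open sets in turn, we need connecting orbits which do not end up in $\Omega$. Let $S$ be the set of points $q$ such that both $q$ and $\sigma q$ are escaping.

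**Lemma VI.1.** $\operatorname{vol}(\{|p|\le r\}\setminus S)=O(r^6)$.

*Proof.* Let $S_0$ be the set of points which are both ascending and descending. A point $(v,w)$ of the ball outside $S_0$ has $v$ or $w$ irregular, or has $\min(|v|,|w|)\le\sqrt r$. By Lemma III.1(b), such points have volume $O(r^4)+O(r^6)$.

If $q\in S_0$ is not escaping, send it to its first forward iterate which is not ascending. By (3.1), this iterate lies in $W$. The resulting map is injective, because the image of an ascending point is never in $S_0$. It preserves volume, so these points $q$ have volume at most $\operatorname{vol}W$. The same bound holds for the points of $S_0$ for which $\sigma q$ is not escaping. ∎

**Lemma VI.2.** *Let $U\not\subset\Omega$ be open, and let $V$ be an open set meeting $S$. Then for some $n\ge1$, the open set $U\cap f^{-n}(V)$ is not contained in $\Omega$.*

*Proof.* Take $q=(v_0,v_{-1})\in S\cap V$, with forward orbit $(v_n,v_{n-1})$. For $w$ near $v_{-1}$, consider the system
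$$\hat v_{-1}=w,\qquad\hat v_n=g_{v_n}(\hat v_{n+1}-R\hat v_{n-1})\quad(n\ge0)$$
on sequences with $\sup_n|\hat v_n-v_n|\le1$. By Lemma IV.1 it is a contraction with very small Lipschitz constant. So its solution gives a holomorphic function $\hat v_0(w)$, with derivative of norm at most 1 and $\hat v_0(v_{-1})=v_0$.

Let $D=\{(\hat v_0(w),w)\}$, with $w$ in a ball about $v_{-1}$ so small that $D\subset V$. Every point of $D$ has a forward orbit tending to infinity. Moreover $\sigma D$ is a plaque centered at the escaping point $\sigma q$.

As in the proof of (c), Theorem V.1 shows that some $f^n(U)$ meets $D$. The corresponding point of $U\cap f^{-n}(V)$ is not in $\Omega$. ∎

*Proof of Theorem I.1(b).* Let $V_1,V_2,\dots$ be the members of a countable base of $\mathbb C^4$ which meet $S$. Set $U_0=\mathbb C^4$. By Lemma VI.2, we can choose inductively $n_k\ge1$ and bounded open sets $U_k\not\subset\Omega$ with
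$$\overline{U_k}\subset U_{k-1}\cap f^{-n_k}(V_k).$$
The forward orbit of a point of $\bigcap_k\overline{U_k}$ meets every $V_k$. Its closure therefore contains $S$, and Lemma VI.1 gives the estimate. ∎

*Proof of Corollary I.2.* The open set $f^{-1}(T)\setminus\overline T$ is disjoint from all its forward images. By Theorem I.1(d) it misses $\mathbb C^4$, so it is empty. Thus $\overline T=f^{-1}(T)$ is both open and closed.

Since $M$ is connected, either $T=\emptyset$ or $\overline T=M$. In the second case $T$ contains $f(M)$. This set is closed and contains $\mathbb C^4$, so $T=M$. ∎
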